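# A short proof that boundary regular points of mass-minimizing integral currents are dense

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Lellis, De Philippis, Hirsch and Massaccesi proved that an area-minimizing integral current of any dimension and codimension, in a $C^{3,a}$ manifold and with $C^{3,a}$ boundary $\Gamma$, is regular on a dense subset of $\Gamma$. We give a short proof. Near a continuity point of the boundary density the current has two sides, with $Q$ and $Q-1$ sheets. Counting each side with the multiplicity of the other produces a stationary cycle, so the problem becomes an interior one. A blow-up shows that classical minimal graphs approximate this cycle to infinite order. A Carleman inequality then shows that it is supported in one of them.

## 1. Introduction

Let $T$ be an $m$-dimensional integral current which minimizes mass in a Riemannian manifold of dimension $m+\bar n$, and suppose that its boundary is an oriented submanifold $\Gamma$. Off $\Gamma$, the singular set of $T$ has dimension at most $m-2$ [Alm, DS3, DS4]. On $\Gamma$, Allard [All] proved regularity wherever the density is $\frac12$, and Hardt and Simon [HS] proved it everywhere for hypersurfaces of Euclidean space. The first result valid for all codimensions and all boundaries is due to De Lellis, De Philippis, Hirsch and Massaccesi [DDHM]. We recall their setting.

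**Assumption 1.1.** Let $0<a<1$. Let $\Sigma\subset\mathbb R^{m+n}$ be a complete $C^{3,a}$ submanifold of dimension $m+\bar n$, and $\Gamma\subset\Sigma$ an oriented $C^{3,a}$ submanifold of dimension $m-1$ without boundary. The integral current $T$ minimizes mass in $\Sigma\cap\mathbf B_2$, and $\partial T=[\![\Gamma]\!]$ in $\mathbf B_2$.

**Definition 1.2.** A point $p\in\Gamma$ is *regular* if, in some neighborhood of $p$, the support of $T$ lies in an $m$-dimensional $C^{3,a}$ submanifold of $\Sigma$ without boundary.

**Theorem 1.3** ([DDHM, Theorem 1.6]). *Under Assumption 1.1 the regular points are dense in $\Gamma\cap\mathbf B_2$.*

The density $\Theta(p)=\lim_{r\downarrow0}\|T\|(\mathbf B_r(p))/(\omega_mr^m)$ is upper semicontinuous on $\Gamma$. By Baire's theorem its continuity points are dense. Theorem 1.3 therefore follows from the next statement.

**Theorem 1.4.** *Under Assumption 1.1 every continuity point of $\Theta|_{\Gamma\cap\mathbf B_2}$ is regular.*

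The proof in [DDHM] builds a boundary version of Almgren's whole theory. It needs a regularity theory for $(Q-\frac12)$-valued minimizers, two boundary Lipschitz approximations, an excess decay theorem, two center manifolds with their normal approximations, and a frequency function adapted to $\Gamma$. The extensions to higher boundary multiplicity [NR, FR] follow the same scheme, and we know of no other proof.

We use no result from these papers, and we do not use Almgren's partial regularity theorem. Beyond classical material, our one substantial input is the *interior* strong approximation theorem, which [DDHM] also takes as known. All that is left of the center manifold is the one-line formula (8.3).

## 2. Plan of the paper and background

### 2.1. Plan of the proof of Theorem 1.4

**Reduction to a stationary cycle.** At a continuity point the density is $Q-\frac12$ for an integer $Q$, and by Allard's theorem we may take $Q\ge2$. As in [DDHM], the current splits into two sides $T^\pm$. In Section 3 we show that
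$$S=(Q-1)T^++Q\,T^-$$
has no boundary and is stationary across $\Gamma$. We have not seen this observation elsewhere. Almgren's theorem cannot be applied to $S$, because multiples of a minimizer need not minimize. We also confine $T^\pm$ to thin wedges, using a barrier in the spirit of [All, Sav].

**Approximation by minimal graphs.** Section 4 writes Almgren's outer and inner variations directly on $S$. Suppose that $S$ lies within distance $h$ of a minimal graph. Section 5 shows that the cubic errors in these identities are $O(h^{2+\alpha})$, and that the barycenter of $S$ is $O(h^{1+\alpha})$-close to another minimal graph. Applying the interior approximation on a Whitney cover is an idea from [DDHM]. Correcting the average of the sheets to a true minimal graph is an idea of Brena, De Lellis and Franceschini [BDF]. Such graphs are glued together in the preprints [OA], whose results we do not need.

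**Contact of infinite order.** In Section 6 we blow up $S$ relative to minimal graphs and show that the limit vanishes. The decisive comparison comes from [DDHM]: only one sheet is attached to $\Gamma$, so any sheet on one side can be joined to any sheet on the other. We record the limiting gradients as a measure, as in [HiS, OA].

**Unique continuation.** Section 7 proves an inequality of Carleman–Aronszajn type [Aro] on $S$. Section 8 uses it to turn contact of infinite order into coincidence. Brena and Decio [BD] proved a related statement, for an interior minimizer and a fixed minimal surface, with Almgren's frequency function.

### 2.2. Notation and quoted results

We write $\mathbf B_r(p)$ for balls of $\mathbb R^{m+n}$ and $B_r(x)$ for balls of $\pi_0=\mathbb R^m\times\{0\}$. The projection onto $\pi_0$ is $\mathbf p$, and $\mathbf C_r(x)=\mathbf p^{-1}(B_r(x))$. The image of $T$ under $p'\mapsto(p'-p)/r$ is $T_{p,r}$. The orthogonal projections onto a plane $\pi$ and onto the tangent plane of a current $R$ are $P_\pi$ and $P_R$. Let $H_R$ be the trace of the second fundamental form $A_\Sigma$ on that tangent plane. We call $R$ *stationary* if
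$$\int(\operatorname{div}_RX+H_R\cdot X)\,d\|R\|=0\qquad\text{for all }X\in C^1_c. \tag{2.1}$$
The current $T$ is stationary off $\Gamma$. We use linear elliptic theory [GT] and the following results.

**(T1) Monotonicity** ([All], [Sim, §17, Lemma 22.2]). For $p\in\Gamma$ the function $e^{Cr}r^{-m}\|T\|(\mathbf B_r(p))$ is nondecreasing, with $C$ locally uniform, and $\Theta(p)\ge\frac12$. If $\Theta(p)=\frac12$, then $p$ is regular, by Allard's theorem and Schauder estimates. A stationary $R$ obeys the same monotonicity at every point. For each affine $m$-plane $\Pi$ it also satisfies
$$\int_{\mathbf C_s(x)}|P_R-P_\Pi|^2\,d\|R\|\le C\int_{\mathbf C_{2s}(x)}\big(s^{-2}\operatorname{dist}(\cdot,\Pi)^2+s^2|H_R|^2\big)\,d\|R\|. \tag{2.2}$$

**(T2) Compactness** ([Sim, §§34–35], [Fed, 5.4]). Let $\Gamma\ni p_k\to p$ and $r_k\downarrow0$. A subsequence of $T_{p_k,r_k}$ converges to a minimizer in $T_p\Sigma$ with boundary $[\![T_p\Gamma]\!]$. The varifolds and the supports converge too. If a product $[\![T_p\Gamma]\!]\times R$ minimizes, so does $R$.

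**(T3) Multiple valued maps** ([DS1, DS2]). Let $(\mathcal A_Q,\mathcal G)$ be the space of unordered $Q$-tuples. Lipschitz maps into $\mathcal A_Q$ extend with comparable Lipschitz constant and supremum. There are a bi-Lipschitz embedding $\boldsymbol\xi$ of $\mathcal A_Q$ in a Euclidean space and a Lipschitz retraction $\boldsymbol\rho$ onto its image. Rellich's theorem and lower semicontinuity of the Dirichlet energy hold. The boundary of a Lipschitz graph is the graph of the boundary values.

For the last two results, let $R$ be an integral current with bounded support and no boundary in $\mathbf C_{4t}$, $t\le1$. Assume $\mathbf p_\sharp R=j[\![B_{4t}]\!]$ with $j\ge1$, and put
$$\mathbf e(A)=\|R\|(\mathbf p^{-1}A)-j|A|=\tfrac12\int_{\mathbf p^{-1}A}|\vec R-\vec\pi_0|^2d\|R\|,\qquad E=\mathbf e(B_{4t})/|B_{4t}|.$$
Suppose $E$ is below a constant depending on $j$ and the dimensions.

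**(T4) Lipschitz approximation** ([DS3, Proposition 3.2]). There is a $j$-valued map on $B_{3t}$, with Lipschitz constant at most $C$, whose graph equals $R$ over the set where the noncentered maximal function of $\mathbf e$ is less than $\frac12$.

**(T5) Almgren's strong approximation** ([DS3, Theorem 2.4]). Suppose also that $R$ minimizes in a $C^2$ graph over $\mathbb R^{m+\bar n}$ of small slope and curvature. Then there are a $j$-valued $f$ on $B_t$ and a closed set $K$ such that $R$ is the graph of $f$ over $K$ and
$$\operatorname{Lip}f\le C(E+t^2)^\sigma,\qquad|B_t\setminus K|+\Big|\mathbf e(B_t)-\tfrac12\int_{B_t}|Df|^2\Big|\le C(E+t^2)^{1+\sigma}t^m.$$
Here $C$ and $\sigma\in(0,\frac12]$ depend only on $j$ and the dimensions.

Expanding the area of the graph over $K$, we see that the mass of $R$ over $B_t\setminus K$ obeys the last bound as well. Over $K$ we have $|\vec R-\vec\pi_0|\le C\operatorname{Lip}f$. This gives the only consequence of (T5) that we need:
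$$\int_{\mathbf C_t}|\vec R-\vec\pi_0|^3\,d\|R\|\le C(E+t^2)^{1+\sigma}t^m. \tag{2.3}$$

## 3. Flat blow-ups and reduction to a stationary cycle

**Lemma 3.1.** *Let $\Gamma\ni p_k\to p$ and $r_k\downarrow0$. Suppose that $\Theta|_\Gamma$ is continuous at $p$, or that it is approximately continuous at $p$ and $p_k\equiv p$. Then $Q=\Theta(p)+\frac12$ is an integer. Every limit of $T_{p_k,r_k}$ has the form $Q[\![\pi^+]\!]+(Q-1)[\![\pi^-]\!]$, where $\pi^\pm$ are the halves into which $T_p\Gamma$ cuts an oriented $m$-plane $\pi$.*

*Proof.* For $\xi\in T_p\Gamma$, either hypothesis gives $p_k'\in\Gamma$ with $(p_k'-p_k)/r_k\to\xi$ and $\Theta(p_k')\to\Theta(p)$. By monotonicity at $p'_k$, all mass ratios of the limit at $\xi$ equal $\Theta(p)$. So the limit is a cone about every point of $T_p\Gamma$. It is therefore the product of $T_p\Gamma$ with a one-dimensional minimizing cone, made of $Q$ rays of one orientation and $Q-1$ of the other. By minimality, any two rays of opposite orientation form a line. ∎

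If $Q=1$, Theorem 1.4 is contained in (T1). If $m=1$, then $T$ is near $p$ a finite sum of geodesic arcs ending at $p$, and Lemma 3.1 puts them on one geodesic. The case $\bar n=0$ is trivial. From now on $0\in\Gamma$ is a continuity point, $m,Q\ge2$, and
$$Q^+=Q,\qquad Q^-=Q-1,\qquad q=Q^+Q^-.$$

**Theorem 3.2.** *The following hold in a small ball $U$ centered at $0$, after a rotation.*

*(a) $T=T^++T^-$, where the supports of $T^\pm$ meet only in $\Gamma$. The current $S=Q^-T^++Q^+T^-$ is stationary and has no boundary.*

*(b) $S_{0,r}\to q[\![\pi_0]\!]$ as $r\downarrow0$, also as varifolds. For each $\varepsilon>0$ there is $r>0$ such that*
$$|P_{\pi_0}^\perp(p'-p)|\le\varepsilon|p'-p|\qquad\text{for }p\in\Gamma\cap\mathbf B_r,\ p'\in\operatorname{spt}T\cap\mathbf B_r. \tag{3.1}$$

*(c) $\mathbf p$ maps $\operatorname{spt}T^\pm\setminus\Gamma$ into the two sides $\Omega^\pm$ of $\gamma=\mathbf p(\Gamma)$.*

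Parts (b) and (c) rest on the following wedge estimate, which we will use again.

**Lemma 3.3.** *There are dimensional constants $\eta_0,C>0$ with this property. Let $p\in\Gamma$, $\overline{\mathbf B}_r(p)\subset U$ and $r(\|A_\Sigma\|_\infty+\|A_\Gamma\|_\infty)\le\eta\le\eta_0$. Take orthonormal coordinates $(x',x_m,w)\in\mathbb R^{m-1}\times\mathbb R\times\mathbb R^n$ centered at $p$, with $T_p\Gamma=\{x_m=0,w=0\}$. If $|w|\le\eta r$ and $\pm x_m\ge-\eta r$ on $\operatorname{spt}T^\pm\cap\overline{\mathbf B}_r(p)$, then on that set*
$$|w|\le C\eta\,(\pm x_m+|x'|^2/r).$$

### 3.1. Proof of Theorem 3.2(a)

Fix a radial $\phi\in C_c(\mathbf B_1)$ with integral $1$ on $m$-planes through the origin. For $p\in\operatorname{spt}T\setminus\Gamma$ put $\rho=\operatorname{dist}(p,\Gamma)$ and
$$\theta(p)=\rho^{-m}\int\phi\big((p'-p)/\rho\big)\,d\|T\|(p').$$
This function is continuous. Apply Lemma 3.1 at scale $\rho$ around the point of $\Gamma$ nearest to $p$. It shows that, as $p\to0$, the only limit values of $\theta$ are $Q^+$ and $Q^-$. So in a small ball $U$ the sets $\{\theta>Q-\frac12\}$ and $\{\theta<Q-\frac12\}$ partition $\operatorname{spt}T\setminus\Gamma$ into relatively open pieces. Let $T^\pm$ be the restrictions of $T$ to them. Shrink $U$ so that $|\Theta-\Theta(0)|<1$ on $\Gamma\cap U$.

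Consider a blow-up at $p\in\Gamma\cap U$ as in Lemma 3.1. Its multiplicities must be $Q^\pm$, and $\theta\to Q^\pm$ near compact subsets of $\pi^\pm\setminus T_p\Gamma$. Hence the rescalings of $T^\pm$ converge to $Q^\pm[\![\pi^\pm]\!]$ and those of $S$ to $q[\![\pi]\!]$, together with their varifolds and supports.

Let $\lambda(X)$ be the left side of (2.1) for $S$. Off $\Gamma$ the current $S$ is locally a multiple of $T$. So $\lambda(X)$ does not change if we multiply $X$ by a cutoff which equals $1$ near $\Gamma$ and is supported within distance $s$ of it. Since $\|S\|(\mathbf B_s(p))\le Cs^m$ for $p\in\Gamma$, letting $s\downarrow0$ gives $|\lambda(X)|\le C\int_\Gamma|X|\,d\mathcal H^{m-1}$. Thus $\lambda$ has a bounded density $\nu$ on $\Gamma$.

Almost every $p\in\Gamma$ is a Lebesgue point of $\nu$ and a point of approximate continuity of $\Theta$. The blow-ups of $S$ at such a point are multiples of planes, hence stationary, so $\nu(p)=0$. Therefore $\lambda=0$. The same argument with test forms gives $\partial S=0$. ∎

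### 3.2. Proof of Lemma 3.3

Take $r=1$ and the sign $+$. Let $b=2x_m-x_m^2+|x'|^2/m$, so that $\Delta b=-2/m$. For small $\eta$ we have $b\ge\frac1{2m}$ on $\operatorname{spt}T^+\cap\partial\mathbf B_1$. On $\Gamma$ we have $|x_m|+|w|\le C\eta|x'|^2$, and so $b\ge|x'|^2/(2m)$. Hence $|w|\le K\eta b$ on both sets, for a dimensional $K>2m^2$.

For small $t>0$ put $g=(|w|^2+t^2)^{1/2}\le1$ and $f=g-K\eta b$. Then $f\le t$ on those two sets. Let $P$ be an orthogonal projection of rank $m$ and $\varsigma=\sum_j|P\nabla w_j|^2$. Then
$$\operatorname{tr}(PD^2g)=\frac{\varsigma-|P\nabla g|^2}{g}\ge\varsigma-|P\nabla g|^2,\qquad\operatorname{tr}(PD^2b)\le-\frac2m+C\varsigma.$$
Also $|P\nabla g|^2\le2|P\nabla f|^2+CK^2\eta^2$. For small $\eta_0$ it follows that
$$\operatorname{tr}(PD^2f)+2|P\nabla f|^2\ge K\eta/m>|H_T||\nabla f|.$$
Let $\chi$ be smooth, nondecreasing, and zero exactly on $(-\infty,2t]$. The field $\chi(f)e^{2f}\nabla f$ is admissible in (2.1) for $T^+$ in $\mathbf B_1\setminus\Gamma$, and the integrand is positive where $f>2t$. So $f\le2t$ on the support. Letting $t\downarrow0$ gives $|w|\le K\eta b$. ∎

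### 3.3. Proof of Theorem 3.2(b), (c)

Fix a small $\eta$. By Section 3.1, for each small $r$ the sets $\operatorname{spt}T^\pm\cap\mathbf B_{4r}$ lie within $\eta r$ of the halves $\pi_r^\pm$ of a plane $\pi_r\supset T_0\Gamma$. Given $p\in\Gamma\cap\mathbf B_r$, rotate $\pi_r$ by $O(r)$ so that it contains $T_p\Gamma$, and apply Lemma 3.3 in $\mathbf B_{2r}(p)$. This gives (3.1) with $\pi_r$ and $C\eta$ in place of $\pi_0$ and $\varepsilon$.

For $p=0$ the lemma shows that every tangent half-plane of $T^\pm$ at $0$ is $C\eta$-close to $\pi_r^\pm$. As $\eta$ is arbitrary, these half-planes are unique. Call them $\pi_0^\pm$; then (b) follows.

Finally, let $p$ be the point of $\Gamma$ nearest to $p'\in\operatorname{spt}T^\pm\setminus\Gamma$. Then $x'=0$ in Lemma 3.3, so $p'-p$ makes an angle $O(\eta)$ with the inner conormal of $\pi_0^\pm$. This gives (c). ∎

### 3.4. Normalization

Write $p=(x,y,z)\in\mathbb R^m\times\mathbb R^{\bar n}\times\mathbb R^{n-\bar n}$ and $L=T_0\Gamma=\{x_m=0\}\subset\pi_0$. Unless we say otherwise, constants now depend only on $m,n,Q,a$. So does the small number $\varepsilon_0$ below. By Theorem 3.2 and the monotonicity formula for $S$, we can dilate and restrict to $\mathbf B_4$ so that the following holds.

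**Assumption 3.4.** $\Sigma$ is the graph $z=\Psi(x,y)$, with $\Psi(0)=0$, $D\Psi(0)=0$ and $\|\Psi\|_{C^{3,a}}\le\varepsilon_0$. The boundary $\Gamma$ is a graph over $L$ of $C^2$ norm at most $\varepsilon_0$. The conclusions of Theorem 3.2 hold in $\mathbf B_4$, with $\varepsilon=\varepsilon_0$ in (3.1). Moreover $\mathbf p_\sharp S=q[\![B_3]\!]$ over $B_3$, and
$$\|S\|(\mathbf B_s(p))\le(q+\varepsilon_0)\omega_ms^m\qquad\text{for }p\in\mathbf B_3,\ s\le1. \tag{3.2}$$

These properties pass to $S_{0,r}$ for every $r\le1$. Integrals of functions on $\operatorname{spt}S$ are taken with respect to $\|S\|$.

## 4. First variations relative to a graph

Let $\varphi:B_r\to\mathbb R^{\bar n}$ satisfy $\|\varphi\|_{C^3}\le\varepsilon_0$, and let $\mathcal M=\{(x,\varphi,\Psi(x,\varphi))\}$. Put $\Lambda=\|\varphi\|_{C^3}+\|\Psi\|_{C^3}$. We only consider points $p$ much closer to $\mathcal M$ than to its edge. The nearest point $\hat p\in\mathcal M$ is then a $C^2$ function of $p$.

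Let $P(p)$ be the projection onto $T_{\hat p}\mathcal M$, and $\vec{\mathcal M}(p)$ the orientation of that plane. Let $\mathsf H(p)$ be the length at $\hat p$ of the mean curvature of $\mathcal M$ *in $\Sigma$*. Define
$$u=p-\hat p,\qquad d=|u|,\qquad J=P^\perp P_S,\qquad\beta=|\vec S-\vec{\mathcal M}|.$$
The matrix $J$ plays the role of the gradient of $u$. The distance $d$ is comparable to $|y-\varphi(x)|$. Using principal angles one checks that
$$|J|^2=\tfrac12|P_S-P|^2,\qquad\beta^2=|J|^2+O(\beta^4),\qquad|JP^\perp|\le C\beta^2. \tag{4.1}$$

**Proposition 4.1.** *For compactly supported $C^1$ functions $f$ and vector fields $Y$,*
$$\int f|J|^2+u\cdot J\nabla f=O\Big(\int|f|\,d\,(\mathsf H+\Lambda d+\Lambda|J|)\Big), \tag{4.2}$$
$$\int d^2\operatorname{div}_SY+2u\cdot JY=O\Big(\Lambda\int d^2|Y|\Big). \tag{4.3}$$
*If $PY=Y$, then also*
$$\int|J|^2\operatorname{tr}(P\,DY)-2\operatorname{tr}(J\,DY\,J^T)=O\Big(\int|Y|\beta(\mathsf H+\Lambda d+\Lambda\beta)+|DY|\beta^3\Big). \tag{4.4}$$

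**Corollary 4.2.** *Where $\mathsf H=0$ we have, for cutoffs $\chi$ and points $p_0\in\operatorname{spt}S$,*
$$\int\chi^2|J|^2\le C\int(\chi^2+|\nabla\chi|^2)d^2,\qquad d(p_0)^2\le Cs^{-m}\int_{\mathbf B_s(p_0)}d^2. \tag{4.5}$$

### 4.1. Outer variations

The Euclidean mean curvature $H_{\mathcal M}$ satisfies
$$|H_{\mathcal M}(\hat p)-H_S(p)|\le\mathsf H+C\Lambda(d+|J|). \tag{4.6}$$
We have $D\hat p=(I-A_u)^{-1}P$, where $A_u$ is the shape operator of $\mathcal M$ in the direction $u$. Therefore
$$\operatorname{div}_Su=|J|^2-H_{\mathcal M}\cdot u+O\big(\Lambda d(d+|J|)\big).$$
Now (2.1) with $X=fu$ gives (4.2). Since $\nabla d^2=2u$, the choice $X=d^2Y$ gives (4.3).

### 4.2. Inner variations

Let $\omega$ be the $m$-form dual to $\vec{\mathcal M}$. Its first two derivatives are $O(\Lambda)$. Since $\partial S=0$, we have $S(\mathrm d\iota_Y\omega)=0$. Subtract this from (2.1) and use Cartan's formula:
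$$0=\int\big[\operatorname{div}_SY-\langle\mathcal L_Y\omega,\vec S\rangle\big]+\big[H_S\cdot Y+\mathrm d\omega(Y\wedge\vec S)\big].$$

In the second bracket we may replace $Y$ by $P_S^\perp Y$, which is $O(\beta|Y|)$. On $\mathcal M$ we have $\mathrm d\omega(V\wedge\vec{\mathcal M})=-H_{\mathcal M}\cdot V$ for every vector $V$. By (4.6), this bracket is $O(|Y|\beta(\mathsf H+\Lambda d+\Lambda\beta))$.

We claim that the first bracket is half the integrand on the left of (4.4), up to the allowed error. This is trivial where $\beta$ is not small. Elsewhere the tangent plane of $S$ is the graph of a linear map $\xi$ from the range of $P$ to that of $P^\perp$, with $J=\xi P+O(\beta^2)$. Then
$$\operatorname{div}_SY=\operatorname{tr}\big(P\,DY(I+\xi)(I+\xi^T\xi)^{-1}P\big)+\operatorname{tr}(P^\perp DY\,P_S),$$
$$\langle\mathcal L_Y\omega,\vec S\rangle=\big(1-\tfrac12|\xi|^2+O(\beta^4)\big)\operatorname{tr}\big(P\,DY(I+\xi)P\big)+\langle D_Y\vec{\mathcal M},\vec S\rangle.$$
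The first terms differ by $\frac12|J|^2\operatorname{tr}(P\,DY)-\operatorname{tr}(J\,DY\,J^T)+O(|DY|\beta^3)$. Let $e_i$ be an orthonormal basis of the range of $P$. Since $PY=Y$, the last terms equal $\sum_i\xi e_i\cdot A_{\mathcal M}(e_i,Y)$ and $\sum_i\xi e_i\cdot A_{\mathcal M}(Y,e_i)$, up to $O(\Lambda|Y|\beta(d+\beta))$. They cancel because $A_{\mathcal M}$ is symmetric. ∎

### 4.3. Proof of Corollary 4.2

The first inequality is (4.2) with $f=\chi^2$. For the second, let $\rho=|p-p_0|$. Let $\phi$ be a smooth nonincreasing cutoff, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Use (4.2) with $f=\int_\rho^\infty t\phi(t/s)\,dt\le s^2\phi(\rho/s)$, and (4.3) with $Y=-\nabla f$. This gives
$$\int d^2\big(m\phi(\rho/s)+\tfrac\rho s\phi'(\rho/s)\big)\le\int d^2\operatorname{div}_SY\le Cs\int d^2\phi(\rho/s).$$
So $e^{Cs}s^{-m}\int d^2\phi(\rho/s)$ is nondecreasing in $s$. The density of $S$ at $p_0$ is at least $1$, and the claim follows. ∎

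## 5. Approximation by minimal graphs

We call $\varphi$ *minimal* if $\mathcal M$ is minimal in $\Sigma$.

**Definition 5.1.** A *fit* for $S$ is a triple $(\varphi,r,h)$ with $0<r\le1$ and $h>0$, such that $\varphi$ is minimal on $B_r$, $\|\varphi\|_{C^3(B_r)}\le\varepsilon_0$, and $|y-\varphi(x)|\le h$ on $\operatorname{spt}S\cap\mathbf C_r$.

The *barycenter* of $S$ is the function $\bar y(x)=q^{-1}\langle S,\mathbf p,x\rangle(y)$, defined by slicing. The height bound in Definition 5.1 implies $\|\bar y-\varphi\|_{L^1(B_r)}\le Ch$.

**Theorem 5.2.** *There are $\alpha\in(0,\frac14]$ and $\bar h,C>0$ such that the following holds for every fit with $h\le\bar h$ and every $\ell$ with $h^\alpha\le\ell<r$.*

*(a) The tilt relative to the graph of $\varphi$ satisfies*
$$\int_{\mathbf C_{r-\ell}}\beta^2\le C\ell^{-2}h^2,\qquad\int_{\mathbf C_{r-\ell}}\beta^3\le C\ell^{-2}h^{2+\alpha}.$$

*(b) There is a minimal $\varphi'$ on $B_{r-\ell}$ with*
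$$\|\bar y-\varphi'\|_{L^1(B_{r-\ell})}\le C\ell^{-C}h^{1+\alpha},\qquad\|\varphi'-\varphi\|_{C^3(B_{r-\ell})}\le C\ell^{-C}h^\alpha.$$

### 5.1. Preliminaries on minimal graphs

The area of $\mathcal M$ is $\int F(x,\varphi,D\varphi)\,dx$. The integrand $F(x,y,\xi)$ is smooth in $\xi$ and $C^{2,a}$ in $(x,y)$. In this class it is $O(\|\Psi\|_{C^{3,a}})$-close to $\sqrt{\det(I+\xi^T\xi)}$ on bounded sets. Minimality is equivalent to a diagonal system
$$g^{ij}(x,\varphi,D\varphi)\,\partial_{ij}\varphi=b(x,\varphi,D\varphi),$$
where $g$ is the induced metric and $\|b\|_{C^{1,a}}\le C\|\Psi\|_{C^{3,a}}$. We need two standard facts.

**(E1)** Let $\varphi,\varphi'$ be minimal on $B_r$, $r\le2$, and let both satisfy $|\varphi|+|D\varphi|+r|D^2\varphi|\le1$. Then for $0<\ell<r$,
$$\|\varphi\|_{C^{3,a}(B_{r-\ell})}\le C\ell^{-C},\qquad\|\varphi-\varphi'\|_{C^2(B_{r-\ell})}\le C\ell^{-C}\|\varphi-\varphi'\|_{L^1(B_r)}.$$
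These are the interior $W^{2,p}$ and Schauder estimates for the system and for the linear system solved by the difference.

**(E2)** Let $\varphi$ be minimal on $B_s$, $s\le1$, and let $\|\varphi\|_{C^3}$ and $\|w\|_{C^{2,a}}$ be at most $\varepsilon_0$. Then there is a minimal $\varphi'$ with boundary values $\varphi+w$ and $\|\varphi'-\varphi\|_{C^{2,a}}\le C\|w\|_{C^{2,a}}$. There is also a minimal function on $B_2$ with zero boundary values and $C^{2,a}$ norm at most $C\|\Psi\|_{C^{3,a}}$.

To see this, write the system as $\Delta\varphi=\mathcal N(\varphi)$. On a ball of radius $C\varepsilon_0$, the map $\mathcal N:C^{2,a}\to C^{0,a}$ has Lipschitz constant $O(\varepsilon_0)$. The Schauder estimate for the Dirichlet problem on $B_s$ is uniform in $s\le2$, so the contraction principle applies.

### 5.2. The tilt relative to a plane

We first replace the excess in (2.3) by the unoriented tilt. A comparison of this kind also appears in [DMS].

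**Lemma 5.3.** *Let $B_{10s}(x)\subset B_2\setminus\gamma$. Suppose $\operatorname{spt}S\cap\mathbf C_{10s}(x)$ lies within $\varepsilon_0s$ of an affine plane $\Pi$ with $|\vec\Pi-\vec\pi_0|\le C\varepsilon_0$. Then*
$$s^{-m}\int_{\mathbf C_{s/2}(x)}|\vec S-\vec\Pi|^3\le C\,\mathsf t^{1+\sigma},\qquad\text{where }\ \mathsf t=s^2+s^{-m}\int_{\mathbf C_{10s}(x)}|P_S-P_\Pi|^2.$$

*Proof.* Restrict to $\mathbf C_{10s}(x)$, where $S=Q^\mp T$. Let $\mathbf C'_R$, $R\le8s$, be the cylinders orthogonal to $\Pi$ and centered at the point of $\Pi$ above $x$. In $\mathbf C'_{8s}$ the current $T$ has no boundary. By a homotopy of projections, it covers the base with multiplicity $Q^\pm$. Put $E(R)=s^{-m}\int_{\mathbf C'_R}|\vec T-\vec\Pi|^2d\|T\|$. By (3.2) and the height bound, $E(8s)\le C\varepsilon_0$.

Suppose $4s\le R\le8s$ and $E(R)\ge s^2$, and let $t=sE(R)^{1/(2m)}$. Subcylinders of $\mathbf C'_R$ of radius $4t$ have excess at most $CE(R)^{1/2}$. Summing (2.3) over a family of them with bounded overlap gives
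$$s^{-m}\int_{\mathbf C'_{R-4t}}|\vec T-\vec\Pi|^3d\|T\|\le CE(R)^{1+\sigma/2}.$$
By (4.1) for the plane $\Pi$, we get $E(R-4t)\le C_1\mathsf t+\frac14E(R)$ with $C_1\ge1$.

Start from $R=8s$ and repeat this step while $E(R)\ge4C_1\mathsf t$. Each step halves $E$, so the total loss of radius is at most $Cs\,\varepsilon_0^{1/(2m)}<4s$. Hence $E(4s)\le4C_1\mathsf t$. Now apply (2.3) with $t=s$. ∎

### 5.3. Proof of Theorem 5.2(a)

Here we only need $\ell\ge h^{1/3}$. By (4.5), $\int_{\mathbf C_{r-\ell/2}}|J|^2\le C\ell^{-2}h^2$. In view of (4.1), it suffices to prove the cubic estimate.

Put $\rho=h^{1-\sigma/4}$. Choose a Whitney cover of $B_{r-\ell}\setminus\gamma$ by balls $B_{s_i/2}(x_i)$, where
$$s_i=\min\{\rho,\operatorname{dist}(x_i,\gamma)/40\}$$
and the balls $B_{20s_i}(x_i)$ have bounded overlap. By (3.1), $S$ has no mass over $\gamma$.

**Balls with $s_i=\rho$.** Let $\Pi$ be tangent to $\mathcal M$ above $x_i$. The height of $S$ over $\Pi$ is at most $h+C\rho^2\ll\rho$, so Lemma 5.3 applies. By (4.5), $\rho^{-m}\int_{\mathbf C_{10\rho}(x_i)}|J|^2\le Ch^2/\rho^2=Ch^{\sigma/2}$. Since $|\vec{\mathcal M}-\vec\Pi|\le C\rho$, we obtain
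$$\int_{\mathbf C_{\rho/2}(x_i)}\beta^3\le Ch^{\sigma^2/2}\int_{\mathbf C_{10\rho}(x_i)}|J|^2+C\rho^{m+2+2\sigma}.$$
These balls contribute at most $C\ell^{-2}h^{2+\sigma^2/2}+Ch^{2+\sigma}$ in total.

**Balls with $s_i<\rho$.** Let $p\in\Gamma$ lie above the point of $\gamma$ nearest to $x_i$. In $\overline{\mathbf B}_{\sqrt h}(p)$ the support of $S$, which contains $\Gamma$, lies within $Ch$ of a tangent plane of $\mathcal M$. There $\Gamma$ also lies within $Ch$ of $p+T_p\Gamma$. So we can move that plane by an angle $O(\sqrt h)$ and a translation $O(h)$ to a plane $\Pi\supset p+T_p\Gamma$. By Theorem 3.2(c), the supports of $T^\pm$ in this ball lie within $Ch$ of the respective halves of $\Pi$.

Apply Lemma 3.3 with radius $\sqrt h$ and $\eta=C\sqrt h$. It shows that $\operatorname{spt}S\cap\mathbf C_{20s_i}(x_i)$ lies within $C\sqrt h\,s_i$ of $\Pi$. By (2.2), Lemma 5.3 applies with $\mathsf t\le Ch$. Since $|\vec{\mathcal M}-\vec\Pi|\le C\sqrt h$,
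$$\int_{\mathbf C_{s_i/2}(x_i)}\beta^3\le Cs_i^mh^{1+\sigma}.$$
All these balls lie within $C\rho$ of $\gamma$, so $\sum s_i^m\le C\rho$. They contribute at most $C\rho h^{1+\sigma}=Ch^{2+3\sigma/4}$.

Thus (a) holds for any $\alpha\le\sigma^2/2$. ∎

### 5.4. Proof of Theorem 5.2(b)

Put $\zeta=y-\varphi(x)$ and $w=\bar y-\varphi$. For test functions $\chi(x)$ we have $S(\chi\,dx)=q\int\chi$ and $S(\chi\zeta\,dx)=q\int\chi w$. Since $\partial S=0$,
$$S(\chi\,dx_1\wedge\dots\wedge\mathrm d\zeta\wedge\dots\wedge dx_m)=-q\int w\,\partial_i\chi,$$
with $\mathrm d\zeta$ in the $i$-th place. By (a), $w$ has bounded variation and $|Dw|(B_{r-\ell/4})\le Ch/\ell$.

Let $\mathcal B$ be the second variation of $\int F$ at $\varphi$, viewed as a bilinear form. Vary $S$ by $(x,y)\mapsto(x,y+t\eta(x))$. Where $\beta$ is small, the tangent plane of $S$ has slope $D\varphi+\xi$ with $|\xi|\le C(\beta+h)$. There the integrand of the first variation is
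$$\big(F_y\cdot\eta+F_\xi:D\eta\big)(x,\varphi+\zeta,D\varphi+\xi)\,\langle dx,\vec S\rangle.$$
Expand to first order in $(\zeta,\xi)$, and write the resulting terms through the three forms above. The remainder is $O((\beta+h)^{1+a}\|\eta\|_{C^1})$, and this bound is trivially true where $\beta$ is not small. The term of order zero integrates to $0$ because $\varphi$ is minimal. The linear term integrates to $q\mathcal B(w,\eta)$. By (a) and Hölder's inequality,
$$|\mathcal B(w,\eta)|\le C(h/\ell)^{1+a}\|\eta\|_{C^1}\qquad\text{for }\eta\in C^1_c(B_{r-\ell/4}). \tag{5.1}$$
By approximation, (5.1) also holds on any smaller ball $B_s$ for $\eta\in C^1(\overline B_s)$ vanishing on $\partial B_s$.

Take $\alpha\le a/(8m+24)$, and let $w_*$ be the mollification of $w$ at scale $h^{2\alpha}$. On $B_{r-\ell/2}$ we have $\|w_*\|_{C^3}\le Ch^{1-a/4}$ and $\|w-w_*\|_{L^1}\le Ch^{1+2\alpha}/\ell$. Choose $s\in(r-\frac34\ell,r-\frac12\ell)$ so that the trace of $w$ satisfies
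$$\|w-w_*\|_{L^1(\partial B_s)}\le C\ell^{-2}h^{1+2\alpha}.$$
Let $\varphi'=\varphi+w'$ be the minimal function on $B_s$ given by (E2), with $w'=w_*$ on $\partial B_s$. Then $\|w'\|_{C^2}\le Ch^{1-a/4}$. The same Taylor expansion gives $|\mathcal B(w',\eta)|\le Ch^{1+a/2}\|\eta\|_{C^1}$.

The operator $\mathcal J$ associated with $\mathcal B$ differs from $-\Delta$ by coefficients that are $O(\varepsilon_0)$ in $C^{0,a}$. So for smooth $g$ with $|g|\le1$ we can solve $\mathcal J\eta=g$ in $B_s$ with zero boundary values. The $W^{2,p}$ estimate gives $\|\eta\|_{C^1}\le C$. Integrating by parts,
$$\Big|\int_{B_s}(w-w')\cdot g\Big|\le|\mathcal B(w-w',\eta)|+C\|w-w_*\|_{L^1(\partial B_s)}\le C\ell^{-2}h^{1+\alpha}.$$
This is the $L^1$ estimate. The $C^3$ estimate follows by interpolating between $\|w'\|_{C^2}\le Ch^{3/4}$ and the $C^{3,a}$ bound in (E1). ∎

## 6. Blow-up and contact of infinite order

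Let $\mathbf h(r)$ be the infimum of those $h$ for which $S_{0,r}$ has a fit $(\varphi,1,h)$. Consider the solutions with zero boundary values in (E2). By (3.1) and (E1), they give fits for $S_{0,r}$ with
$$h+\|\varphi\|_{C^3(B_1)}\to0\qquad\text{as }r\downarrow0. \tag{6.1}$$

**Theorem 6.1.** *For every $N$, $\mathbf h(r)=O(r^N)$ as $r\downarrow0$.*

**Proposition 6.2.** *Let $r_k\downarrow0$, and let $(\varphi_k,1,h_k)$ be fits for $S_k=S_{0,r_k}$ with $h_k\to0$. Then $\mathbf h(r_k/4)=o(h_k)$ along a subsequence.*

The proposition implies that, for each $\eta>0$, $\mathbf h(r/4)\le\eta\,\mathbf h(r)$ for all small $r$. Otherwise we could choose $r_k\downarrow0$ and $\mathbf h(r_k)<h_k<\mathbf h(r_k/4)/\eta$. Iteration gives Theorem 6.1. The rest of this section proves the proposition. A subscript $k$ marks objects rescaled by $r_k$.

### 6.1. The blow-up

By (3.1), $\varphi_k\to0$ uniformly. Replace $\varphi_k$ by the function given by Theorem 5.2(b) with $\ell=\frac1{16}$. By (E1), $(\varphi_k,\frac78,Ch_k)$ is now a fit, and on $B_{7/8}$
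$$\|\varphi_k\|_{C^3}\to0,\qquad\|\bar y_k-\varphi_k\|_{L^1}=o(h_k). \tag{6.2}$$

Let $Z_k$ be the image of $S_k\llcorner\mathbf C_{3/4}$ under $(x,y,z)\mapsto(x,y-\varphi_k(x))$. Then $|\vec Z_k-\vec\pi_0|\le C(\beta+h_k)$. By Theorem 5.2(a) and Young's inequality, the excess measure of $Z_k$ is at most $\frac14\,dx$ plus a measure of mass $o(h_k^2)$. So by (T4) and the maximal inequality, $Z_k$ is a Lipschitz graph over a set $K_k\subset B_{1/2}$ with $|B_{1/2}\setminus K_k|=o(h_k^2)$. Its mass over $B_{1/2}\setminus K_k$ is also $o(h_k^2)$.

Over $\Omega_k^\pm$ all multiplicities are divisible by $Q^\mp$. Dividing, we obtain $Q^\pm$-valued Lipschitz maps $f_k^\pm$ on $K_k\cap\Omega_k^\pm$. Write $\Gamma_k$ as the graph of $\varphi_k+\psi_k$ over $\gamma_k$, and set $f_k^\pm=Q^\pm[\![\psi_k]\!]$ on $\gamma_k$. By (3.1) the maps remain uniformly Lipschitz. Extend them to $\Omega_k^\pm\cap B_{1/2}$ by (T3).

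For a pair $g=(g^+,g^-)$, let $\mathbf G(g)$ be the sum of the graphs in $\Sigma_k$ of $\varphi_k+g^\pm$. The pair $f_k$ satisfies $|f_k|\le Ch_k$ and
$$\|T_k-\mathbf G(f_k)\|(\mathbf C_{1/2})=o(h_k^2),\qquad\int|Df_k|^2\le Ch_k^2,\qquad\int|Df_k|^3=o(h_k^2). \tag{6.3}$$

Let $\langle\cdot\rangle=\frac1{Q^\pm}\sum_i$ denote the average over the sheets, on either side. The function $\bar f_k=\langle f_{k,i}\rangle$ is Lipschitz across $\gamma_k$, where it equals $\psi_k$. By (6.2) and (6.3), $\bar f_k/h_k\rightharpoonup0$ in $W^{1,2}$. The maps
$$v_k^\pm=\sum_i[\![(f^\pm_{k,i}-\bar f_k)/h_k]\!]$$
vanish on $\gamma_k$; extend them by zero. Along a subsequence they converge in $L^2$. The limit is a pair $v=(v^+,v^-)$ of bounded $W^{1,2}$ maps on the two halves of $B_{1/2}$, with zero average and zero trace on $L$. We may also assume that $h_k^{-2}\langle Df_{k,i}^TDf_{k,i}\rangle\,dx$ converges weakly to a nonnegative matrix valued measure $\mathsf D$. Put
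$$W=\langle|v_i|^2\rangle,\qquad\mu=\operatorname{tr}\mathsf D.$$

**Lemma 6.3.** *The following hold in $B_{1/2}$.*

*(a) $\Delta W=2\mu$ and $\operatorname{div}(2\mathsf D-\mu I)=0$.*

*(b) $\mu\ge\langle|Dv_i|^2\rangle\,dx$, and $\mathsf D(\xi,\xi)+\lambda\,\partial_\xi W+\lambda^2W\ge0$ for all $\xi\in\mathbb R^m$ and $\lambda\in\mathbb R$.*

*(c) Let $B_s\Subset B_{s'}\Subset B_{1/2}$ be balls with a common center on $L$, and let $A=\overline B_{s'}\setminus B_s$. Let $w$ be a Lipschitz pair with $w^+=w^-+[\![0]\!]$ on $L$, which vanishes on $L\setminus B_{s/2}$. Then*
$$\int_{B_s}|Dv|^2\le\int_{B_s}|Dw|^2+C\mu(A)+C\int_A\Big(|Dw|^2+\frac{\mathcal G(v,w)^2}{(s'-s)^2}\Big).$$

*Proof.* (a) On the sheet $f_{k,i}$ we have $d=(1+o(1))|f_{k,i}|$ and
$$J^TJ=Df_{k,i}^TDf_{k,i}+o(1)\big(|Df_{k,i}|^2+h_k^2\big)+O(|Df_{k,i}|^3).$$
On both sides of $\gamma_k$, integration against $\|S_k\|/q$ corresponds to the average $\langle\cdot\rangle$. Moreover $\mathsf H=0$ and $\Lambda\to0$. Combine (4.2) for $f=\phi(x)$ with (4.3) for $Y=\nabla\phi$, divide by $qh_k^2$, and use (6.3). This gives the first identity. The second comes in the same way from (4.4) with $Y=PY_0(x)$, where $Y_0\in C_c^\infty(B_{1/2},\mathbb R^m)$.

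(b) The first inequality is lower semicontinuity. The second is the limit of $h_k^{-2}\langle|\partial_\xi f_{k,i}+\lambda f_{k,i}|^2\rangle\ge0$.

(c) Let $w_k$ be $w$ composed with the shear in $x_m$ that takes $\gamma_k$ to $L$. Let $\chi$ be a cutoff between $B_s$ and $B_{s'}$. Define
$$\tilde v_k^\pm=\boldsymbol\xi^{-1}\boldsymbol\rho\big(\chi\,\boldsymbol\xi(w_k^\pm)+(1-\chi)\,\boldsymbol\xi(v_k^\pm)\big),\qquad g_k^\pm=\sum_i[\![\bar f_k+h_k\tilde v^\pm_{k,i}]\!].$$
For large $k$ both $w_k$ and $v_k$ vanish on $\gamma_k\setminus B_s$. So $g_k^+=g_k^-+[\![\psi_k]\!]$ on all of $\gamma_k$, and $g_k=f_k$ outside $B_{s'}$. Hence $T_k+\mathbf G(g_k)-\mathbf G(f_k)$ is a competitor for $T_k$. By (6.3),
$$\mathbf M(\mathbf G(f_k))\le\mathbf M(\mathbf G(g_k))+o(h_k^2).$$

Expand $F_k(x,\varphi_k+\zeta,D\varphi_k+\xi)$ in $(\zeta,\xi)$. Beyond the affine part it equals $\frac12|\xi|^2+o(1)(|\zeta|^2+|\xi|^2)+O(|\xi|^3)$. The affine parts of the two masses agree, because $\varphi_k$ is minimal and $\sum_ig_{k,i}-\sum_if_{k,i}$ is a compactly supported Lipschitz function. Also $|Dg_k|\le C|Df_k|+O(h_k)$. So (6.3) gives
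$$\int_{B_{s'}}|Df_k|^2\le\int_{B_{s'}}|Dg_k|^2+o(h_k^2).$$
On $B_s$ we have
$$|Dg_k|^2-|Df_k|^2=h_k^2\big(|Dw_k|^2-|Dv_k|^2\big)+2h_k\,D\bar f_k:D\sum_iw_{k,i}.$$
The last term integrates to $o(h_k^2)$, since $\sum_iw_{k,i}$ converges strongly in $W^{1,2}$. On $A$ we have
$$|Dg_k|^2\le C|Df_k|^2+Ch_k^2\big(|Dw_k|^2+(s'-s)^{-2}\mathcal G(v_k,w_k)^2\big).$$
Divide by $h_k^2$ and let $k\to\infty$. ∎

### 6.2. The limit vanishes

**Step 1: linear growth.** We have $|\nabla W|^2\le4W\langle|Dv_i|^2\rangle$. By Lemma 6.3(a), (b), $\sqrt{W+t}$ is subharmonic for each $t>0$, and hence so is $\sqrt W$. It is bounded and has zero trace on $L$. Comparison with harmonic functions in half balls, followed by $\Delta W=2\mu$, gives locally in $B_{1/2}$
$$W\le Cx_m^2,\qquad\mu(B_t(x_0))\le Ct^m\quad\text{for }x_0\in L. \tag{6.4}$$

**Step 2: tangent maps.** Off $L$ we compute
$$\Delta\frac W{|x_m|}=\frac1{|x_m|}\Big(2\mu-\frac{2\partial_mW}{x_m}+\frac{2W}{x_m^2}\Big)\ge2|x_m|\,\big\langle|D(v_i/x_m)|^2\big\rangle.$$
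Test with a fixed cutoff multiplied by $\chi(|x_m|/t)$, where $\chi=0$ near $0$ and $\chi=1$ on $[1,\infty)$. By (6.4) the left side stays bounded as $t\downarrow0$. So $|x_m||D(v/x_m)|^2$ is locally integrable. By the density theorem for measures, $\mathcal H^{m-1}$-almost every $x_0\in L$ satisfies
$$t^{1-m}\int_{B_t(x_0)}|x_m||D(v/x_m)|^2\to0\qquad\text{as }t\downarrow0.$$
Fix such a point. By (6.4) the maps $t^{-1}v(x_0+t\,\cdot)$ are locally bounded in $W^{1,2}$. Any limit $v_\infty$ has $D(v_\infty/x_m)=0$, so
$$v_\infty^\pm=\sum_i[\![a_i^\pm x_m]\!],\qquad\sum_ia_i^\pm=0.$$

**Step 3: joining two sheets.** Pass to a subsequence along which the rescalings of $\mu$ converge too. Choose $s$ so that their limit does not charge $\partial B_s$. Fix $i,j$, and obtain $w$ from $v_\infty$ by adding the same $\zeta\in C_c^\infty(B_{s/2})$ to the sheets $a_i^+x_m$ and $a_j^-x_m$. This $w$ is admissible in Lemma 6.3(c), which is invariant under scaling. Letting $t\downarrow0$ and then $s'\downarrow s$ gives
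$$\int_{B_s}|Dv_\infty|^2\le\int_{B_s}|Dw|^2.$$
So these two sheets form a harmonic function, that is, $a_i^+=a_j^-$. This holds for all $i,j$ and the averages vanish, so $v_\infty=0$.

Since $\Delta W=2\mu$, it follows that $t^{-m}\mu(B_t(x_0))\to0$ for almost every $x_0\in L$. Integrate in $x_0$, using (6.4) and dominated convergence:
$$\mu(K\cap\{|x_m|<t\})=o(t)\qquad\text{for compact }K\subset B_{1/2}. \tag{6.5}$$

**Step 4: unique continuation.** Multiply test functions by a cutoff which rises from $0$ to $1$ in $\{0<x_m<t\}$, and let $t\downarrow0$. By (6.4) and (6.5), the identities in (a) and the second inequality in (b) remain true after we set $W$ and $\mathsf D$ equal to zero on $\{x_m\le0\}$. These relations are linear, so they also survive mollification. We may therefore assume that $W$ and $\mathsf D$ are smooth and vanish near $x_0=-\epsilon e_m$, with $\epsilon>0$ small.

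We now use Almgren's frequency computation. Put $I(t)=t^{1-m}\int_{\partial B_t(x_0)}W$, and let a dot denote $t\,d/dt$. The two identities give
$$\dot I=t^{2-m}\int_{\partial B_t}\partial_\nu W=2t^{2-m}\int_{B_t}\mu,\qquad\ddot I=4t^{3-m}\int_{\partial B_t}\mathsf D(\nu,\nu).$$
The inequality gives $(\partial_\nu W)^2\le4W\,\mathsf D(\nu,\nu)$, and hence $\dot I^2\le I\ddot I$. So $\log I$ is convex in $\log t$ wherever $I>0$. A convex function cannot tend to $-\infty$ at a finite endpoint. Since $I$ vanishes for small $t$, it vanishes identically. Thus $v^+=0$, and likewise $v^-=0$.

### 6.3. Proof of Proposition 6.2

Since $v=0$ and $\bar f_k/h_k\to0$ in $L^2$, we have $\int_{\mathbf C_{1/2}}d^2\,d\|S_k\|=o(h_k^2)$. By (4.5), $d=o(h_k)$ uniformly on $\operatorname{spt}S_k\cap\mathbf C_{1/4}$. So $4\varphi_k(\cdot/4)$ gives a fit for $S_{0,r_k/4}$ of height $o(h_k)$. ∎

## 7. A Carleman inequality

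In this section $r=|x|$, and $\varphi$ need not be minimal. We use the notation of Section 4 and put
$$\vartheta=\beta+d/r,\qquad c(r)=(e^r/r)^\tau.$$

**Theorem 7.1.** *Let $\|\varphi\|_{C^3(B_{1/2})}\le\varepsilon_0$, $\varphi(0)=0$ and $D\varphi(0)=0$. If $\tau$ is larger than a constant, then every nonnegative $\chi\in C_c^1(B_{1/4}\setminus\{0\})$ satisfies*
$$\int\chi\,c\,d^2\le C\tau^3\,\mathcal R,\qquad\text{where }\ \mathcal R=\int c\,\big[\chi(\mathsf H^2+\vartheta^3)+|\nabla\chi|\,\vartheta^2\big].$$

*Proof.* Regard $x$ as a vector of $\mathbb R^{m+n}$, and put
$$V=Px,\qquad\varsigma=|V|^2/r^2,\qquad U=u/r,\qquad Z=JV/r.$$
On $\operatorname{spt}S$ we have $|P-P_{\pi_0}|\le C\varepsilon_0r$ and $|DP|\le C\varepsilon_0$. Therefore $\varsigma=1+O(\varepsilon_0r)$, and both $DV$ and $D(V/\varsigma)$ equal $P+O(\varepsilon_0r)$. Also $V\cdot x=\varsigma r^2$, and $Jx=rZ+O(r\beta^2)$ by (4.1).

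Let a dot denote $r\,d/dr$, and define
$$\lambda=\tau(1-r),\qquad\kappa=\lambda-(m-2)+r/2,\qquad b=\kappa c.$$
Then $\dot c=-\lambda c$, while $b$, $\dot b$, $\ddot b$ are $O(\tau c)$, $O(\tau^2c)$, $O(\tau^3c)$. Use (4.4) with $Y=\chi cV/\varsigma$, (4.2) with $f=\chi b$, and (4.3) with $Y=\chi\dot bV/(2r^2)$. We get
$$\int\chi\big[(m-2-\lambda)c\,|J|^2+2\lambda c\,|Z|^2/\varsigma\big]=O(\mathcal E),$$
$$\int\chi\big[b\,|J|^2+\dot b\;U\cdot Z\big]=O(\mathcal E),$$
$$\int\chi\big[\tfrac12(\ddot b+(m-2)\dot b)\,\varsigma|U|^2+\dot b\;U\cdot Z\big]=O(\mathcal E),$$
where
$$\mathcal E=\varepsilon_0\int\chi\,c\,r\,(|J|^2+\tau^2|U|^2)+\varepsilon_0^{-1}\tau^3\mathcal R$$
and the implied constants do not depend on $\varepsilon_0$ or $\tau$. Indeed, up to such constants, every discarded term is bounded by one of
$$\chi cr\,(\beta+\tau|U|)\big(\mathsf H+\varepsilon_0\beta+\varepsilon_0\tau|U|\big),\qquad\tau^3\chi c\,\vartheta^3,\qquad\tau^2|\nabla\chi|\,c\,\vartheta^2.$$
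The first is handled by Young's inequality and $\beta^2\le|J|^2+C\beta^3$.

Add the three identities. The coefficient of $|J|^2$ is $cr/2$. Completing the square,
$$2\lambda c\,|Z|^2/\varsigma+2\dot b\;U\cdot Z\ge-\frac{\dot b^2}{2\lambda c}\,\varsigma|U|^2.$$
So the coefficient of $\frac12c\,\varsigma|U|^2$ is at least
$$\frac{\ddot b+(m-2)\dot b}{c}-\frac{\dot b^2}{\lambda c^2}=\lambda\kappa(\lambda-m+2-\kappa)-\dot\lambda\kappa+\ddot\kappa+\dot\kappa(2\kappa-2\lambda+m-2)-\frac{\dot\kappa^2}\lambda.$$
This equals $\kappa r(\tau-\lambda/2)+O(\tau r)$, which is at least $\tau^2r/4$ for $r\le\frac14$ and large $\tau$. We conclude that
$$\int\chi\,c\,r\,(|J|^2+\tau^2|U|^2)\le C\mathcal E.$$
For small $\varepsilon_0$ the first part of $\mathcal E$ is absorbed on the left. Finally, $r|U|^2\ge d^2$. ∎

## 8. Final unique continuation argument

We construct fits whose heights halve at each step, and show that their radii stay away from zero. For a small $\delta>0$ put
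$$h_k=2^{-k}h_0,\qquad\ell_k=h_k^\delta.$$
Write $X\lesssim Y$ if $X\le C\ell_k^{-C_*}Y$, where $C_*$ depends only on $m,n,Q,a$, and $C$ may also depend on $\delta$. Only finitely many such estimates occur, so one $C_*$ serves for all. Fix $\delta$ with $\delta(C_*+1)<\alpha/4$. For small $h_0$,
$$X\lesssim Y\quad\Longrightarrow\quad\ell_k^{-1}X\le h_k^{-\alpha/4}Y. \tag{8.1}$$

### 8.1. A sequence of fits

By Theorem 6.1, after a dilation there are constants $C_N$ such that $\mathbf h(s)<C_Ns^N$ for all $s\le1$. These constants remain valid after further dilations. By (6.1) we can therefore also assume that $S$ has a fit $(\varphi_0,r_0,h_0)$ with $r_0=1$, $\|\varphi_0\|_{C^3}\le\varepsilon_0/2$, and $h_0$ as small as we wish.

Suppose $(\varphi_k,r_k,h_k)$ is a fit with $r_k\ge\ell_k^{1/2}$. Let $\varphi_{k+1}$ be the minimal function on $B_{r_k-\ell_k}$ given by Theorem 5.2(b). Let $r_{k+1}$ be the largest $r\in[0,r_k-4\ell_k]$ such that $|y-\varphi_{k+1}|\le h_{k+1}$ on $\operatorname{spt}S\cap\mathbf C_r$.

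Call $k$ *stopped* if $r_{k+1}<r_k-4\ell_k$. In that case there is $p_k\in\operatorname{spt}S$ with $|x|=r_{k+1}$ and $|y-\varphi_{k+1}(x)|\ge h_{k+1}$.

**Lemma 8.1.** *If $h_0$ is small, the construction continues for all $k$. Moreover*
$$r_k\ge\ell_k^{1/2},\qquad\text{and}\qquad h_k=O(r_k^N)\ \text{ for every }N. \tag{8.2}$$

*Proof.* The $C^3$ norms increase in total by at most $\sum h_k^{\alpha/2}\le\varepsilon_0/4$. So only (8.2) needs proof.

Let $k$ be stopped and put $s=r_{k+1}+2\ell_k$. Rescaling a fit for $S_{0,s}$ gives a minimal function on $B_s$ which satisfies the hypothesis of (E1) and is within $C_Ns^N$ of the support. Both it and $\varphi_{k+1}$ are close to $\bar y$ in $L^1(B_s)$. Evaluating their difference below $p_k$ by (E1), we get
$$h_{k+1}\lesssim C_Ns^N+h_k^{1+\alpha}.$$
By (8.1), $h_k^2\le C_Ns^N$ for every $N$. Taking one fixed $N\ge8/\delta$ and then $h_0$ small gives $r_{k+1}\ge\max\{2\ell_k^{1/2},s/2\}$.

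Until the next stopped index, the radius decreases by at most $4\sum_{i>k}\ell_i\le C\ell_k\le r_{k+1}/2$. Before the first stopped index it stays above $\frac12$. Both claims follow. ∎

### 8.2. Proof of Theorem 1.4

Let $r_\infty=\lim r_k$. If $r_\infty>0$, then $\varphi_k$ converges in $C^3(B_{r_\infty})$ to a minimal function. Its graph is $C^{3,a}$ and contains $\operatorname{spt}S=\operatorname{spt}T$ near $0$, so $0$ is regular. We assume $r_\infty=0$ and derive a contradiction.

**Gluing.** Let $0\le\chi_k\le1$ be supported in $B_{r_k-2\ell_k}$ and equal to $1$ on $B_{r_k-3\ell_k}$, with $|D^i\chi_k|\le C\ell_k^{-i}$. On $B_{1/2}$ define
$$\varphi=\varphi_1+\sum_{k\ge1}\chi_k\,(\varphi_{k+1}-\varphi_k). \tag{8.3}$$
For $k\ge1$, both $\varphi_k$ and $\varphi_{k+1}$ are close to $\bar y$ in $L^1$. By Theorem 5.2(b) and (E1), the $k$-th summand is $\lesssim h_k^{1+\alpha}$ in $C^2$ and $\lesssim h_k^\alpha$ in $C^3$. So $\|\varphi\|_{C^3}\le\varepsilon_0$. For large $k$ we also have
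$$\|\varphi-\varphi_k\|_{C^2(B_{r_k})}\lesssim h_k^{1+\alpha},\qquad\varphi=\varphi_{k+1}\ \text{ where }\big||x|-r_{k+1}\big|<\ell_{k+1}. \tag{8.4}$$
By (3.1) and (8.2), $\sup_{B_{r_k}}|\varphi|=o(r_k)$. Hence $\varphi(0)=0$ and $D\varphi(0)=0$, and Theorem 7.1 applies to $\varphi$.

From now on $d$, $\vartheta$ and $\mathsf H$ refer to $\varphi$. Let $A_k=\mathbf C_{r_k-\ell_k}\setminus\mathbf C_{r_{k+1}-\ell_{k+1}}$. On $A_k$ we have $|x|\ge\ell_k$. So Theorem 5.2(a) and (8.4) give
$$\int_{A_k}\vartheta^2\lesssim h_k^2,\qquad\int_{A_k}(\mathsf H^2+\vartheta^3)\lesssim h_k^{2+\alpha}. \tag{8.5}$$
If $k$ is stopped, then $\varphi$ is minimal near $p_k$ by (8.4), and (4.5) gives
$$h_k^2\lesssim\int_{\mathbf B_{\ell_{k+1}/2}(p_k)}d^2,\qquad\mathbf B_{\ell_{k+1}/2}(p_k)\subset A_k. \tag{8.6}$$

**Stopped steps are short.** Let $j$ be a large stopped index. Put $\tau=\ell_j^{-1/4}$ and $c_k=c(r_{k+1})$. For $k\ge j$ we have $\tau^3\le\ell_k^{-1}$ and, by (8.2), $\tau\ell_k/r_{k+1}\le C\ell_j^{1/4}$. So $c$ varies by at most a factor $2$ within distance $4\ell_k$ of $r_k$, and likewise of $r_{k+1}$. By (8.2) again, $\sum_kc_kh_k<\infty$.

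Apply Theorem 7.1 with $\chi=\chi_j-\chi_i$, and use (8.1), (8.5) and (8.6). The term containing $\nabla\chi_i$ is at most $c_ih_i$, so it disappears as $i\to\infty$. We obtain
$$\sum_{\substack{k\ge j\\k\text{ stopped}}}c_kh_k^{2+\alpha/4}\le\sum_{k\ge j}c_kh_k^{2+3\alpha/4}+c(r_j)\,h_j.$$
If $k>j$ is not stopped, then $c_k\le2c_{k-1}$, so the $k$-th term on the right is at most half the previous one. The sum on the right is therefore at most twice its part over stopped indices. For large $j$ this is at most half the left side. Absorbing it and keeping only $k=j$, we find
$$\Big(\frac{r_j}{r_{j+1}}\Big)^{\tau/2}\le\frac{c(r_{j+1})}{c(r_j)}\le h_j^{-2},\qquad\text{so}\qquad\log\frac{r_j}{r_{j+1}}\le4\,\ell_j^{1/4}\log\frac1{h_j}.$$

**Conclusion.** If $j$ is not stopped, then $\log(r_j/r_{j+1})\le C\ell_j^{1/2}$ by (8.2). Both bounds are summable in $j$, which contradicts $r_\infty=0$. This proves Theorem 1.4, and with it Theorem 1.3. ∎
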